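\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qz}{\mathbb Q}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Tz}{\mathbb T}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Ez}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Mixing actions with non-conjugate Cartan subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L36, 37A20, 37A25}
\keywords{Cartan subalgebra, mixing action, orbit equivalence}

\begin{document}

\begin{abstract}\noindent
We construct a free probability measure preserving action of
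$\Fz_2\times\Zz$ which is mixing of all orders and whose crossed
product has infinitely many Cartan subalgebras, no two of them
conjugate by an automorphism. This answers a question of Popa. For
$\Fz_\infty\times\Zz$ we obtain a continuum of such subalgebras. For
every countably infinite group $\Gamma$ with the Haagerup property,
$\Gamma\times\Zz$ has a free mixing action whose crossed product has
more than one Cartan subalgebra up to unitary conjugacy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this note is to exhibit free mixing actions of
non-amenable groups $G$ for which the factor $L^\infty(X)\rtimes G$
does not have a unique Cartan subalgebra. Popa asked in
\cite{PoProb} whether such actions exist. His question accompanies
the conjecture that for a Bernoulli action of a non-amenable group
the Cartan subalgebra is unique up to unitary conjugacy. Our examples
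show that mixing of all orders does not suffice for such a
conclusion, even if conjugation by arbitrary automorphisms is allowed.

Our starting point is Cuntz's observation \cite[Theorems 6.4 and
6.5]{Cu} that the $ax+b$-group over $\Qz$ gives the same crossed
product whether it acts on the finite adeles or on $\Rz$. Behind it
lies the fact that the crossed product of a compact abelian group by
a dense subgroup has a second, dual, description, and that this
description persists when further affine transformations are adjoined.

The first II$_1$ factor with two Cartan subalgebras not conjugate by
an automorphism is due to Connes and Jones \cite{CJ}. Ozawa and Popa
\cite{OP} obtained examples from the duality just described, and
further ones appear in \cite{PV1,SV,KV}. From Speelman and Vaes
\cite{SV} we take the idea of dualizing only a part of the compact
group. Spaas \cite{Sp} showed that a McDuff factor with a Cartan
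subalgebra has unclassifiably many up to unitary conjugacy. In the
other direction, Popa and Vaes \cite{PV2,PV3} proved uniqueness for
all free ergodic actions of non-abelian free groups and of
non-elementary hyperbolic groups. We know of no earlier mixing action
of a non-amenable group for which uniqueness fails, for either notion
of conjugacy.

At first sight duality excludes mixing, since it needs an infinite
subgroup acting by translations on a compact group. The crossed
product, however, depends only on the orbits. We write down an action
to which duality applies, and then show that its orbits are those of
a mixing action of $\Gamma\times\Zz$ (Theorem \ref{mixing}). This
works for every countably infinite group $\Gamma$ with the Haagerup
property, and it settles the question for unitary conjugacy (Theorem
\ref{unitary}).

The last section treats free groups $\Gamma$. There we distinguish
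the Cartan subalgebras by means of the characters of $\Gamma$ which
are limits of coboundaries. We find infinitely many whose equivalence
relations are pairwise non-isomorphic, and a continuum if
$\Gamma=\Fz_\infty$ (Theorem \ref{free}).

\section{An action containing the translations of a compact
group}\label{action}

All actions preserve a probability measure on a standard space, and
null sets are neglected. Finite sets and compact groups carry their
uniform measures, and products carry product measures. Throughout,
$\Gamma$ is a countably infinite group.

\begin{definition}\label{signs}
A system of signs for $\Gamma$ is a sequence of actions of $\Gamma$
on spaces $(W_k,\nu_k)$, $k\geq1$, the first of which is free, with
measurable maps $\sigma_k:W_k\to\{\pm1\}$ such that the numbers
$a_k(g)=\nu_k\{w\mid\sigma_k(gw)=\sigma_k(w)\}$ satisfy
$$\lim_{g\to\infty}a_k(g)=\tfrac12\ \text{ for each }k,\qquad
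\sum_k(1-a_k(g))<\infty\ \text{ for each }g.$$
\end{definition}

\begin{lemma}\label{haag}
If $\Gamma$ has the Haagerup property, it has a system of signs.
\end{lemma}

\begin{proof}
We use the Gaussian construction of \cite{CW}. By assumption there are
normalized positive definite functions $\varphi_k$ which vanish at
infinity and tend to $1$ pointwise. Taking real parts and a
subsequence, we may assume that they are real and that
$\sum_k\arccos\varphi_k(g)<\infty$ for all $g$. Let $W_k=\Rz^\Gamma$
carry the centred Gaussian measure with covariance
$\varphi_k(g^{-1}h)$, and let $\sigma_k(w)$ be the sign of $w(e)$.
Then $a_k(g)=1-\frac1\pi\arccos\varphi_k(g)$. To ensure freeness,
multiply $W_1$ by a Bernoulli shift.
\end{proof}

Fix a system of signs. Let $H$ be the projective limit of finite
abelian groups $H_k$, $k\geq1$, along surjections
$H_{k+1}\to H_k$, written $\theta\mapsto\bar\theta$. Let
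$\chi:\Gamma\to H$ be a homomorphism. We also write $\chi(g)$ for its
image in any $H_k$. With $J_k=\Zz/2^k$ put
$$K=\prod_kH_k,\qquad D=\bigoplus_kH_k,\qquad
J=\prod_kJ_k,\qquad L=\bigoplus_kJ_k .$$
Thus $H$ is a closed subgroup and $D$ a dense subgroup of $K$. Put
$B_k=J_k\times H_k$ and
$$\Lambda=L\times D=\bigoplus_kB_k,\qquad
L_k=\bigoplus_{i\leq k}J_i,\qquad
\Lambda_k=\bigoplus_{i\leq k}B_i,\qquad N_k=|\Lambda_k|.$$
We have $N_0=1$, and $N_k/N_{k-1}=|B_k|\geq2^k$.

Divide $\Zz/N_k=\{0,\ldots,N_k-1\}$ into $|B_k|$ intervals of length
$N_{k-1}$, called \emph{blocks}. An \emph{arrangement} of level $k$ is
a bijection $\beta:\Zz/N_k\to B_k\times\Zz/N_{k-1}$ of the form
\begin{equation}\label{arr}
\beta(p)=\bigl(m(C),\,p+o(C)\bigr)\qquad\text{for $p$ in the block $C$.}
\end{equation}
Here $m$ is a bijection from the set of blocks to $B_k$, and $o$ is
any map from the set of blocks to $\Zz/N_{k-1}$. Let $P_k$ be the
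finite set of these arrangements. A \emph{label} of level $k$ is an
element $(\beta^+,\beta^-,w)$ of
$$\Omega_k=P_k\times P_k\times W_k .$$
The group $\Gamma$ acts on $\Omega_k$ through the last factor. We
consider the spaces
$$Y=J\times\prod_k\Omega_k^{L/L_k},\qquad X=Y\times K.$$
The measure on $X$ is denoted by $\mu$, and points are written
$x=(j,\omega,\theta)$ with $j=(j_k)$, $\omega=(\omega_k(v))_{k\geq1,\,v\in
L/L_k}$ and $\theta=(\theta_k)$. We let $(g,l,d)\in\Gamma\times
L\times D$ act by
$$j\mapsto j+l,\qquad \omega_k(v)\mapsto g\,\omega_k(v+l),\qquad
\theta\mapsto\theta+\chi(g)+d .$$
Looking at the coordinates $j$ and $\omega_1(0)$, we see that
$\Gamma\times L$ acts freely on $Y$. Hence $\Gamma\times\Lambda$ acts
freely on $X$.

\begin{definition}
We denote by $\cR(H,\chi)$ the orbit equivalence relation of this
action, and by $M(H,\chi)$ the crossed product
$L^\infty(X)\rtimes(\Gamma\times\Lambda)$.
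\end{definition}

Note that, up to isomorphism, the action on $Y$ depends on $H$ only
through the orders of the groups $H_k$.

\section{A mixing action with the same orbits}

We shall enumerate each $\Lambda_k$-orbit cyclically and pass to the
limit. This is a form of cutting and stacking. The use of random
offsets to produce mixing goes back to Ornstein \cite{Or}.

For $x\in X$ write $\omega_k(0)=(\beta^+,\beta^-,w)$ and put
$$w_k(x)=w,\qquad \beta_k(x)=\beta^{\sigma_k(w)},\qquad
b_k(x)=(j_k,\ \theta_k-\bar\theta_{k+1})\in B_k .$$
The functions $w_k$ and $\beta_k$ are invariant under $\Lambda_k$. The
function $b_k$ is invariant under $\Lambda_{k-1}$. It is also
invariant under $\Gamma$, because $\chi(g)$ cancels in the difference.
Define $p_k:X\to\Zz/N_k$ recursively by $p_0=0$ and
\begin{equation}\label{pos}
\beta_k(x)\bigl(p_k(x)\bigr)=\bigl(b_k(x),p_{k-1}(x)\bigr).
\end{equation}

\begin{lemma}\label{bij}
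The map $p_k$ is bijective on every $\Lambda_k$-orbit.
\end{lemma}

\begin{proof}
On such an orbit $\beta_k$ and $\theta_{k+1}$ are constant. Hence
$b_k$ enumerates the $\Lambda_{k-1}$-orbits contained in it. By
induction $p_{k-1}$ is bijective on each of these.
\end{proof}

For $\gamma=(g,n)\in\Gamma\times\Zz$ let $\alpha^k_\gamma x$ be the
unique point with
$$\alpha^k_\gamma x\in\Lambda_k\,gx,\qquad
p_k(\alpha^k_\gamma x)=p_k(x)+n .$$
By Lemma \ref{bij} we may identify $X$ with
$X/\Lambda_k\times\Zz/N_k$, and $\alpha^k$ becomes the product of the
actions of $\Gamma$ and $\Zz$ on the two factors. It is therefore a
measure preserving action of $\Gamma\times\Zz$.

Let $\|n\|_k$ be the distance from $n$ to $N_k\Zz$, and put
$$\delta_k(n)=\max\Bigl(0,\,1-\frac{\|n\|_k}{N_{k-1}}\Bigr),\qquad
q_k(g,n)=a_k(g)\,\delta_k(n).$$
Since there are at least two blocks, $\delta_k(n)$ is the proportion
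of those $p\in\Zz/N_k$ for which $p$ and $p+n$ lie in the same block.

\begin{lemma}\label{compare}
Let $\gamma=(g,n)$. Suppose that
$\sigma_k(gw_k(x))=\sigma_k(w_k(x))$ and that $p_k(x)$ and $p_k(x)+n$
lie in the same block. Then $\alpha^k_\gamma x=\alpha^{k-1}_\gamma x$.
The set of these $x$ has measure $q_k(\gamma)$.
\end{lemma}

\begin{proof}
The point $x'=\alpha^{k-1}_\gamma x$ lies in $\Lambda_{k-1}gx$. Thus
$b_k(x')=b_k(x)$ and $\beta_k(x')=\beta_k(gx)=\beta_k(x)$. Moreover
$p_{k-1}(x')=p_{k-1}(x)+n$. Now (\ref{arr}) and (\ref{pos}) give
$p_k(x')=p_k(x)+n$, so that $x'=\alpha^k_\gamma x$. The last assertion
holds because $p_k$ is uniformly distributed and independent of the
$\Lambda_k$-invariant function $w_k$.
\end{proof}

\begin{proposition}\label{orbits}
For every $\gamma$ and almost every $x$ the sequence
$\alpha^k_\gamma x$ is eventually constant. Its limit $\alpha_\gamma x$
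defines a free action of $\Gamma\times\Zz$ with orbit relation
$\cR(H,\chi)$. The orbits of $\Zz$ are those of $\Lambda$.
\end{proposition}

\begin{proof}
We have $1-q_k(g,n)\leq1-a_k(g)+|n|/N_{k-1}$, and this is summable in
$k$. Lemma \ref{compare} and the Borel--Cantelli lemma give the first
assertion. In particular
$\mu\{\alpha_\gamma\neq\alpha^k_\gamma\}\to0$, so $\alpha_\gamma$
preserves $\mu$. Since
$$\mu\{\alpha_\gamma\alpha_{\gamma'}\neq
\alpha^k_\gamma\alpha^k_{\gamma'}\}\leq
\mu\{\alpha_{\gamma'}\neq\alpha^k_{\gamma'}\}+
\mu\{\alpha_\gamma\neq\alpha^k_\gamma\},$$
the group law passes to the limit. By construction
\begin{equation}\label{coset}
\alpha_{(g,n)}x\in\Lambda\,gx .
\end{equation}

Let $\lambda\in\Lambda_k$. The positions $p_{k+1}(x)$ and
$p_{k+1}(\lambda x)$ lie in the same block, so
$\lambda x=\alpha^{k+1}_{(e,n)}x$ for some $n$, depending on $x$, with
$|n|<N_k$. For $i\geq k+2$, Lemma \ref{compare} gives
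$\alpha^i_{(e,n)}x=\alpha^{i-1}_{(e,n)}x$ for all such $n$, unless
$p_i(x)$ is among the first $N_k$ or the last $N_k$ points of its
block. Hence $\lambda x$ lies in the $\Zz$-orbit of $x$ outside a set
of measure at most
$$\sum_{i\geq k+2}\frac{2N_k}{N_{i-1}}\leq\frac{4N_k}{N_{k+1}}
\leq2^{1-k}.$$
For a given $\lambda$ we can take $k$ arbitrarily large. Thus $\Zz$
and $\Lambda$ have the same orbits, and by (\ref{coset}) so do
$\Gamma\times\Zz$ and $\Gamma\times\Lambda$.

If $\alpha_{(g,n)}x=x$, then $g=e$ by (\ref{coset}) and the freeness of
the original action. As the $\Zz$-orbits are infinite, also $n=0$.
\end{proof}

To compute correlations we describe $\alpha^k$ on a factor of $X$. Put
$$Z_k=\prod_{i\leq k}\Omega_i^{L_k/L_i},\qquad
X_k=Z_k\times H_{k+1}\times\Zz/N_k,$$
and define $\pi_k:X\to X_k$ by
$$\pi_k(x)=(z,\theta_{k+1},p_k(x)),\qquad
z_i(v)=\omega_i(v-j_1-\ldots-j_k).$$
The variables $z$, $\theta_{k+1}$ and $(j_i,\theta_i)_{i\leq k}$ are
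independent, and $p_k$ is a function of them. The group $\Lambda_k$
fixes the first two and translates the third. By Lemma \ref{bij} it
follows that $\pi_k$ is measure preserving and generates the same
$\sigma$-algebra as the coordinates
$$j_1,\ldots,j_k,\qquad\theta_1,\ldots,\theta_{k+1},\qquad
\omega_i(v)\quad(i\leq k,\ v\in L_k/L_i).$$
These $\sigma$-algebras increase and generate that of $X$. The map
$\pi_k$ carries $\alpha^k$ to the action
$$(g,n)(z,\theta,p)=(gz,\ \theta+\chi(g),\ p+n).$$
From $L_k=L_{k-1}\times J_k$ we get $Z_k=Z_{k-1}^{J_k}\times\Omega_k$.
By (\ref{pos}), $\pi_{k-1}$ is the composition of $\pi_k$ with the map
\begin{equation}\label{down}
\bigl((z^j)_{j\in J_k},(\beta^+,\beta^-,w),\theta,p\bigr)\longmapsto
(z^j,\ \bar\theta+h,\ u),
\end{equation}
where $j,h,u$ on the right are determined by
$((j,h),u)=\beta^{\sigma_k(w)}(p)$.

Now fix $\gamma_i=(g_i,n_i)$ and sets $E_i\subset X$, for
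$1\leq i\leq r$, and assume that the $E_i$ are measurable with respect
to $\pi_l$. For $k\geq l$ and $\emptyset\neq I\subset\{1,\ldots,r\}$ put
$$c_k(I)=\mu\{x\mid\alpha^k_{\gamma_i}x\in E_i\text{ for all }i\in I\}.$$

\begin{lemma}\label{split}
For $k>l$ there is a random partition $\Pi$ of $I$ such that
\begin{itemize}
\item[(a)] two indices $i,i'$ lie in the same class with probability
$q_k(\gamma_i\gamma_{i'}^{-1})$;
\item[(b)] $\bigl|c_k(I)-\Ez\prod_{F\in\Pi}c_{k-1}(F)\bigr|\leq
|I|^2\,2^{-k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a random point of $X_k$, with independent coordinates as on the
left of (\ref{down}). Put $i$ and $i'$ in the same class if
$\sigma_k(g_iw)=\sigma_k(g_{i'}w)$ and if $p+n_i$ and $p+n_{i'}$ lie in
the same block. This defines $\Pi$, and (a) is clear.

Condition on $w$, $p$ and $\theta$. Then $\Pi$ is fixed. Each class
$F$ determines a sign and a block $C$, and different classes determine
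different pairs of this kind. Write the arrangement $\beta^\pm$
belonging to this sign as in (\ref{arr}), and put
$$(j_F,h_F)=m(C),\qquad o_F=o(C),\qquad
x_F=(z^{j_F},\ \bar\theta+h_F,\ p+o_F)\in X_{k-1}.$$
For $i\in F$, the map (\ref{down}) sends the translate of our point by
$\gamma_i$ to
$$(g_iz^{j_F},\ \bar\theta+\chi(g_i)+h_F,\ p+n_i+o_F)=\gamma_ix_F .$$

For two different classes, the elements $(j_F,h_F)$ of $B_k$ are
independent and uniform if the signs differ. If the signs agree, they
form a uniformly chosen pair of distinct elements. In both cases
their first components coincide with probability at most $2^{-k}$.
Hence, outside an event of probability at most $|I|^22^{-k}$, the
$j_F$ are pairwise distinct.

Condition further on any pairwise distinct values of the $j_F$. Then
all the $h_F$, $o_F$ and $z^{j_F}$ are independent. The $h_F$ and $o_F$
are uniform, and the $z^{j_F}$ are distributed according to the measure
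of $Z_{k-1}$. So the $x_F$ are independent random points of $X_{k-1}$.
The conditional probability of the event defining $c_k(I)$ is thus
$\prod_Fc_{k-1}(F)$, and (b) follows.
\end{proof}

\begin{theorem}\label{mixing}
The action $\alpha$ is mixing of all orders. That is, for all $r$ and
all measurable $E_1,\ldots,E_r\subset X$,
$$\mu\Bigl(\bigcap_i\alpha_{\gamma_i}^{-1}E_i\Bigr)\longrightarrow
\prod_i\mu(E_i)$$
as $\gamma_i\gamma_{i'}^{-1}\to\infty$ for all $i\neq i'$.
\end{theorem}

\begin{proof}
By approximation we may assume that the $E_i$ are measurable with
respect to $\pi_l$ for one, hence for every, sufficiently large $l$.

Let $s>l$ and let $\Pi_s$ be the partition of $\{1,\ldots,r\}$ with one
class. For $k=s,\ldots,l+1$ obtain $\Pi_{k-1}$ by splitting the classes
of $\Pi_k$, independently of each other and of the earlier steps, as
in Lemma \ref{split}. All $c_k(I)$ lie in $[0,1]$, and
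$\sum_{I\in\Pi_k}|I|^2\leq r^2$. By (b), the step from $k$ to $k-1$
therefore changes $\Ez\prod_{I\in\Pi_k}c_k(I)$ by at most $r^22^{-k}$.
By (a), two indices $i,i'$ lie in the same class of $\Pi_l$ with
probability $\prod_{l<k\leq s}q_k(\gamma_i\gamma_{i'}^{-1})$. If all
classes of $\Pi_l$ are singletons, then
$\prod_{I\in\Pi_l}c_l(I)=\prod_i\mu(E_i)$. Letting $s\to\infty$, we get
$$\Bigl|\mu\Bigl(\bigcap_i\alpha_{\gamma_i}^{-1}E_i\Bigr)-
\prod_i\mu(E_i)\Bigr|\leq
r^22^{-l}+\sum_{i<i'}\prod_{k>l}q_k(\gamma_i\gamma_{i'}^{-1}).$$

As $l$ can be taken arbitrarily large, it remains to see that, for
fixed $l$, the functions $\prod_{k>l}a_k$ on $\Gamma$ and
$\prod_{k>l}\delta_k$ on $\Zz$ vanish at infinity. For the first this
holds because each factor lies in $[0,1]$ and tends to $1/2$. For the
second, let $N_{k-1}\leq|n|<N_k$ with $k>l$. If $\delta_k(n)\neq0$,
then $N_k-|n|<N_{k-1}$, and so
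$$\delta_{k+1}(n)=1-\frac{|n|}{N_k}<\frac{N_{k-1}}{N_k}\leq2^{-k}.$$
Thus $\delta_k(n)\delta_{k+1}(n)\leq2^{-k}$ in every case.
\end{proof}

In particular $\Zz$, and therefore $\Lambda$, acts ergodically. The
crossed product of a free action depends only on the orbit relation
\cite{FM}. Thus $M(H,\chi)$ is the II$_1$ factor
$L^\infty(X)\rtimes_\alpha(\Gamma\times\Zz)$, with the same subalgebra
$L^\infty(X)$.

\section{Cartan subalgebras obtained by duality}

The algebra $L^\infty(K)\rtimes D$ is generated by the unitaries $u_d$,
$d\in D$, and the characters $\kappa\in\widehat K$. They satisfy
\begin{equation}\label{weyl}
\kappa\,u_d=\kappa(d)\,u_d\,\kappa .
\end{equation}
Exchanging their roles, one obtains
$L^\infty(\widehat D)\rtimes\widehat K$. For the dense subgroup $\Zz$ of
its profinite completion, these are the two pictures of the
Bunce--Deddens algebra which in \cite{Cu} belong to the finite places
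and to the infinite place. We now carry out this exchange inside
$M(H,\chi)$, using the original action of $\Gamma\times\Lambda$.

Recall that a Cartan subalgebra $A$ of a II$_1$ factor $M$ is a maximal
abelian subalgebra whose normalizer generates $M$. It determines an
equivalence relation on the spectrum of $A$. This is the orbit
relation of any countable group of normalizing unitaries which
together with $A$ generates $M$. Cartan subalgebras which are conjugate
by an automorphism have isomorphic relations \cite{FM}.

Let $H'\subset H$ be a closed subgroup, with image $H'_k$ in $H_k$. Put
$K'=\prod_kH'_k$ and $D'=\bigoplus_kH'_k$. Denote by $A(H')$ the von
Neumann subalgebra of $M(H,\chi)$ generated by $L^\infty(Y\times K/K')$
and the $u_d$ with $d\in D'$. Thus $A(0)=L^\infty(X)$.

\begin{proposition}\label{dual}
The algebra $A(H')$ is a Cartan subalgebra of $M(H,\chi)$. Its
equivalence relation is isomorphic to $\cR(H/H'\times H',\chi')$, where
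$\chi'(g)=(\chi(g)+H',0)$ and the finite quotients are
$H_k/H'_k\times H'_k$.
\end{proposition}

\begin{proof}
The two families of generators commute and are independent for the
trace. Hence
$$A(H')=L^\infty(Y\times K/K'\times\widehat{D'}).$$
Let $\sum f_\gamma u_\gamma$, with $\gamma\in\Gamma\times\Lambda$ and
$f_\gamma\in L^\infty(X)$, commute with $A(H')$. Since $D\cap K'=D'$,
the group $(\Gamma\times\Lambda)/D'$ acts freely on $Y\times K/K'$.
Therefore $f_\gamma=0$ unless $\gamma\in D'$. Commutation with the
$u_d$ shows that each $f_\gamma$ is invariant under $D'$, hence under
its closure $K'$. So $A(H')$ is maximal abelian.

The unitaries $u_\gamma$, $\gamma\in\Gamma\times\Lambda$, normalize
$A(H')$. They act in the given way on $Y\times K/K'$, and trivially on
$\widehat{D'}$ because $D'$ is central. By (\ref{weyl}) the characters
$\kappa\in\widehat K$ also normalize $A(H')$. They act trivially on
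$Y\times K/K'$, and on $\widehat{D'}=\prod_k\widehat{H'_k}$ they give
exactly the translations by $\bigoplus_k\widehat{H'_k}$. These
unitaries and $L^\infty(Y)$ generate $M(H,\chi)$, so $A(H')$ is a
Cartan subalgebra. Choosing isomorphisms $\widehat{H'_k}\cong H'_k$, we
recognize the action of Section \ref{action} for the pair
$(H/H'\times H',\chi')$.
\end{proof}

\begin{theorem}\label{unitary}
Let $\Gamma$ be a countably infinite group with the Haagerup property.
Then $\Gamma\times\Zz$ has a free action on a probability space $X$
which is mixing of all orders and for which
$L^\infty(X)\rtimes(\Gamma\times\Zz)$ contains a Cartan subalgebra not
unitarily conjugate to $L^\infty(X)$.
\end{theorem}

\begin{proof}
Take a system of signs from Lemma \ref{haag}, all $H_k$ equal to
$H=\Zz/2$, and $\chi=0$. By Proposition \ref{orbits}, Theorem
\ref{mixing} and Proposition \ref{dual}, we only have to show that
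$A(H)$ is not unitarily conjugate to $A(0)$. Let $E$ be the trace
preserving expectation onto $A(0)$. For all $y,y'\in M(H,\chi)$ we have
$\|E(yu_dy')\|_2\to0$ as $d\to\infty$ in $D$, as one sees by
approximating $y,y'$ with finite sums $\sum f_\gamma u_\gamma$. A
unitary $v$ with $vA(H)v^*=A(0)$ would give $\|E(vu_dv^*)\|_2=1$ for all
$d$.
\end{proof}

\begin{remark}
In this example $\cR(H,\chi)$ is a direct product with the ergodic
hyperfinite relation given by $D$ on $K$. It is thus stable in the sense
of Jones and Schmidt \cite{JS}. Conversely, a mixing action with stable
orbit relation has asymptotically invariant sets $E_k$ of measure $1/2$.
The positive definite functions $\gamma\mapsto4\mu(\gamma E_k\cap E_k)-1$
then vanish at infinity and tend to $1$. Hence $\Gamma\times\Zz$ has a
free mixing action with stable orbit relation if and only if $\Gamma$
has the Haagerup property.
\end{remark}

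\section{The case of free groups}

From now on $\Gamma$ is free on a finite or countably infinite set
$s_1,s_2,\ldots$ of at least two generators. Let $|g|$ be the length of
the reduced word $g$, where $s_i^{\pm1}$ counts with weight $i$. Then
$|g|\to\infty$ as $g\to\infty$.

We use a particular system of signs, given by the symmetric Markov
chains on the Cayley tree. Their correlations are the functions of
Haagerup \cite{Ha}. Put $t_k=1-2^{-k}$ and $W_k=\{\pm1\}^\Gamma$, with
$(gw)(h)=w(g^{-1}h)$. A configuration $w$ is determined by $w(e)$ and
the \emph{edge variables} $w(g)w(gs_i)$, and these can be prescribed
freely. Let $\nu_k$ be the measure for which they are all independent,
$w(e)$ has mean $0$ and $w(g)w(gs_i)$ has mean $t_k^{\,i}$.

This measure is invariant under $\Gamma$ and under the flip
$w\mapsto-w$. The quotient by the flip is given by the edge variables.
It is a non-trivial Bernoulli shift, so the action is free. With
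$\sigma_k(w)=w(e)$ we have $a_k(g)=(1+t_k^{|g|})/2$, and the conditions
of Definition \ref{signs} hold.

We next define an invariant. Let $\cR$ be the orbit relation of a free
action of $\Gamma\times\Delta$, where $\Delta$ is a countable amenable
group acting ergodically. Let $c:\cR\to\Gamma$ be the cocycle given by
$c((g,\lambda)x,x)=g$.

\begin{definition}
We denote by $\cE(\cR)$ the set of $\psi\in\Hom(\Gamma,\Tz)$ for which
there are measurable $\Tz$-valued functions $f_m$ such that
$$f_m(Tx)\overline{f_m(x)}\longrightarrow\psi(c(Tx,x))$$
in measure, for every $T$ in the full group $[\cR]$.
\end{definition}

It is enough to test the convergence for $T\in\Gamma\times\Delta$. A
diagonal argument then shows that $\cE(\cR)$ is a closed subgroup of the
compact group $\Hom(\Gamma,\Tz)$.

To see that it depends only on $\cR$, we use the following special case
of a theorem of Popa and Vaes (\cite[Theorem 1.6]{PV2}, see also
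\cite[Theorem 1.4]{PV3}). \emph{Let $M=Q\rtimes\Gamma$ for a trace
preserving action on an amenable tracial von Neumann algebra $Q$. Let
$Q'\subset M$ be an amenable subalgebra whose normalizer generates $M$.
Then there is no sequence of unitaries $v_m\in Q'$ such that
$\|E_Q(yv_my')\|_2\to0$ for all $y,y'\in M$.} The conclusion is Popa's
intertwining condition \cite{Po}. The other alternative in their theorem
would make $M$ amenable, which is impossible since $\Gamma$ is not. The
passage to cocycles below is a standard argument.

\begin{lemma}\label{inv}
The isomorphism class of the group $\cE(\cR)$ depends only on the
isomorphism class of $\cR$.
\end{lemma}

\begin{proof}
Let $\cR$, on a space $X$, be given in two ways as above, by actions of
$\Gamma\times\Delta$ and $\Gamma\times\Delta'$. Denote by $c,c'$ the two
cocycles and by $\cS,\cS'$ the orbit relations of $\Delta,\Delta'$. We
apply the quoted theorem to the von Neumann algebra of $\cR$, with
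$Q=L^\infty(X)\rtimes\Delta$ and $Q'=L^\infty(X)\rtimes\Delta'$.

For $T\in[\cS']$, the corresponding unitary $u_T\in Q'$ satisfies
$$\|E_Q(u_gu_Tu_h)\|_2^2=\mu\{x\mid c(Tx,x)=g^{-1}h^{-1}\}
\qquad(g,h\in\Gamma).$$
Hence there are a finite set $F\subset\Gamma$ and $\varepsilon>0$ with
$\mu\{x\mid c(Tx,x)\in F\}\geq\varepsilon$ for all $T\in[\cS']$. Let
$[\cS']$ act on $X\times\Gamma$ by $T(x,h)=(Tx,c(Tx,x)h)$. Every
translate of $1_{X\times\{e\}}$ has inner product at least $\varepsilon$
with $1_{X\times F}$. The vector of minimal norm in the closed convex
hull of these translates is therefore a non-zero invariant function
$\eta\geq0$ in $L^2(X\times\Gamma)$.

By ergodicity of $\cS'$, the function $\eta(x,\cdot)\in\ell^2(\Gamma)$ is
non-zero for almost all $x$. Let $F_x$ be the finite set on which it is
maximal. Then $F_y=c(y,x)F_x$ for $(y,x)\in\cS'$. Being torsion free,
$\Gamma$ acts freely on its non-empty finite subsets. Choose a
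representative in each orbit, and let $b(x)\in\Gamma$ be the element
moving the representative to $F_x$. The cocycle
$$\tilde c(y,x)=b(y)^{-1}c(y,x)b(x)$$
is trivial on $\cS'$. If $g\in\Gamma$ acts through the second action, the
function $x\mapsto\tilde c(gx,x)$ is $\Delta'$-invariant, so it is a
constant $\varphi(g)$. Thus $c$ is cohomologous to $\varphi\circ c'$ for
an endomorphism $\varphi$ of $\Gamma$. It follows that
$\psi\mapsto\psi\circ\varphi$ maps the group $\cE$ defined by $c$ into
the one defined by $c'$.

By symmetry $c'$ is cohomologous to $\varphi'\circ c$ for some
$\varphi'$. Then $c$ is cohomologous to $\varphi\varphi'\circ c$. Both
cocycles are trivial on the ergodic relation $\cS$, so the function
implementing this equivalence is constant. Hence $\varphi\varphi'$ is an
inner automorphism, and so is $\varphi'\varphi$. The two maps on
characters are therefore inverse to each other.
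\end{proof}

We do not need all of $\cE(\cR)$. Passing to squares removes the
contribution of the signs.

\begin{lemma}\label{squares}
The group $\{\psi^2\mid\psi\in\cE(\cR(H,\chi))\}$ is the closure of
$$\{(\rho\circ\chi)^2\mid\rho\in\widehat H\}$$
in $\Hom(\Gamma,\Tz)$.
\end{lemma}

\begin{proof}
A character $\rho$ of $H$ factors through $H_k$ for all large $k$. The
function $f_k(x)=\rho(\theta_k)$ is invariant under $\Lambda_{k-1}$, and
$f_k(gx)=\rho(\chi(g))f_k(x)$ for $g\in\Gamma$. So $\rho\circ\chi$
belongs to the compact group $\cE(\cR(H,\chi))$. This gives one
inclusion.

Conversely let $\psi\in\cE(\cR(H,\chi))$. Let $F\subset\Gamma$ be a finite
set containing $s_1,s_2$, and let $\varepsilon>0$. There is a unit vector
$f\in L^2(X)$ with
$$\sum_{g\in F}\|f\circ g-\psi(g)f\|^2<\varepsilon .$$
Let $V$ be the product of one copy of $\{\pm1\}$ for each label. It acts
on $Y$ by flipping the configurations $w$ in the individual labels, and
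this action commutes with $\Gamma$. Expand $f$ according to the
characters of $V\times K$:
$$f(y,\theta)=\sum_{\zeta\in\widehat V,\ \kappa\in\widehat K}
f_{\zeta,\kappa}(y)\,\kappa(\theta).$$
The summands lie in mutually orthogonal $\Gamma$-invariant subspaces.
With $\psi_\kappa=(\kappa\circ\chi)\,\overline\psi$ we obtain
$$\sum_{\zeta,\kappa}\|f_{\zeta,\kappa}\|^2=1,\qquad
\sum_{\zeta,\kappa}\sum_{g\in F}
\|\psi_\kappa(g)\,f_{\zeta,\kappa}\circ g-f_{\zeta,\kappa}\|^2
<\varepsilon .$$
Hence, for some pair $\zeta,\kappa$, a suitable multiple $\xi$ of
$f_{\zeta,\kappa}$ is a unit vector with
$\sum_{g\in F}\|\psi_\kappa(g)\,\xi\circ g-\xi\|^2<\varepsilon$.

Put $\eta=\xi^2/|\xi|$, with $\eta=0$ where $\xi=0$. The map
$re^{it}\mapsto re^{2it}$ is $2$-Lipschitz on $\mathbb C$, so $\eta$ is a
unit vector with
\begin{equation}\label{sq}
\sum_{g\in F}\|\psi_\kappa(g)^2\,\eta\circ g-\eta\|^2<4\varepsilon .
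\end{equation}
Since $\zeta^2=1$, the function $\eta$ is $V$-invariant. Now $Y/V$ is the
product of a space with trivial action of $\Gamma$ (the coordinate $j$ and
the arrangements) and of a Bernoulli shift (the edge variables). Thus
$\eta=\eta_0+\eta_1$, where $\eta_0$ is $\Gamma$-invariant and $\eta_1$
lies in a multiple of the regular representation.

The regular representation is equivalent to its product with any
character, and the group generated by $s_1,s_2$ is not amenable. Hence
(\ref{sq}) gives $\|\eta_1\|^2\leq C\varepsilon$ with an absolute constant
$C$. For small $\varepsilon$ we thus have $\|\eta_0\|^2\geq1/2$. Projecting
(\ref{sq}) onto the invariant vectors, we get
$$\sum_{g\in F}\bigl|\kappa(\chi(g))^2-\psi(g)^2\bigr|^2<8\varepsilon .$$
As $\kappa$ restricts to a character of $H$, this proves the other
inclusion.
\end{proof}

\begin{theorem}\label{free}
Let $\Gamma$ be a countable non-abelian free group. Then
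$\Gamma\times\Zz$ has a free action on a probability space $X$ which is
mixing of all orders and for which $L^\infty(X)\rtimes(\Gamma\times\Zz)$
contains an infinite family of Cartan subalgebras, including
$L^\infty(X)$, with pairwise non-isomorphic equivalence relations. In
particular no two of them are conjugate by an automorphism. If
$\Gamma=\Fz_\infty$, the family can be chosen to have the cardinality of
the continuum.
\end{theorem}

\begin{proof}
By Proposition \ref{orbits} and Theorem \ref{mixing}, every $M(H,\chi)$ is
the crossed product of an action of the required kind. By Proposition
\ref{dual} and Lemmas \ref{inv} and \ref{squares}, the equivalence
relation of the Cartan subalgebra $A(H')$ determines, up to isomorphism,
the group
$$G(H')=\overline{\{(\rho\circ\chi)^2\mid\rho\in\widehat H,\
\rho|_{H'}=1\}}\ \subset\Hom(\Gamma,\Tz).$$

Let $H=\Zz_3$ be the group of $3$-adic integers, with $H_k=\Zz/3^k$. Put
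$\chi(s_1)=1$ and $\chi(s_i)=0$ for $i>1$. Then $G(3^m\Zz_3)$ is cyclic of
order $3^m$ for each $m\geq0$, while $G(0)$ is a circle. This proves the
first assertion.

For $\Gamma=\Fz_\infty$, let $\ell_1,\ell_2,\ldots$ be the odd primes. Put
$H=\prod_i\Zz/\ell_i$ and $H_k=\prod_{i\leq k}\Zz/\ell_i$, and let
$\chi(s_i)$ be a generator of the $i$-th factor. For a set $\Sigma$ of
indices take $H'=\prod_{i\notin\Sigma}\Zz/\ell_i$. Then
$G(H')\cong\prod_{i\in\Sigma}\Zz/\ell_i$. This group has an element of
order $\ell_i$ exactly when $i\in\Sigma$, so it determines $\Sigma$.
\end{proof}

\begin{remark}
By Proposition \ref{dual} and Theorem \ref{mixing}, each of these
equivalence relations is itself the orbit relation of a free mixing
action of $\Gamma\times\Zz$. The inclusion of $A(H')$ in $M(H,\chi)$ may
however involve a $2$-cocycle, and we do not assert that these actions
have isomorphic crossed products.

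The sets $\{x\mid j_k\text{ even}\}$ are asymptotically invariant, so our
actions are not strongly ergodic. The construction therefore leaves open
whether uniqueness can fail for a strongly ergodic mixing action, and in
particular it does not decide Popa's conjecture on Bernoulli actions.
\end{remark}

\end{document}
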